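\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}

\title[Unramified $2$-group extensions]{The typical number of unramified $2$-group extensions of a quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $2$-group $G$ we determine the power of $\log X$ in the number of quadratic fields of odd discriminant up to $X$ which have an unramified $G$-extension. Outside a boundary case we also determine the exponential growth rate, in the number of ramified primes, of the number of such extensions of a typical field. Both answers come from maximizing an entropy, with one term for each quotient group. The typical rate can be strictly smaller than the rate predicted for the mean.
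\end{abstract}

\maketitle

\section{Introduction}

The Cohen--Lenstra heuristics \cite{CL} predict how class groups of quadratic fields are distributed. Their non-abelian version asks how many unramified extensions with a given Galois group a quadratic field has. We study this question for $2$-groups of arbitrary nilpotency class.

Let $\mathcal D_X^\pm$ be the set of odd fundamental discriminants with $0<\pm d\le X$. The words ``almost all'' and ``in probability'' refer to either of these sets as $X\to\infty$. Let $G'$ be a finite $2$-group, $G$ a subgroup of index $2$, and $C$ the set of involutions in $G'\setminus G$. The pair $(G',G)$ is \emph{admissible} if $C$ generates $G'$. Let $r$ be the number of conjugacy classes in $C$.

Define $f(d)$ to be the number of surjections $\Gal(\overline\Q/\Q)\to G'$ for which $G$ fixes $K=\Q(\sqrt d)$ and the resulting field is unramified over $K$ at every place. This is $|\mathrm{Aut}(G',G)|$ times the number of such fields.

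Wood \cite{Wood} conjectured that $f$ has infinite mean when $r>1$, and her heuristics give $r^{\omega(d)}$ as its average size. Alberts and Klys found the distribution of $f$ for the quaternion group.

\begin{thm}[Alberts--Klys \cite{AK}]\label{thm:AK}
For $(G',G)=(H_8\rtimes C_2,H_8)$, the number of extensions divided by $3^{\omega(d)}$ tends in probability to $1/32$ for $d<0$ and to $1/192$ for $d>0$.
\end{thm}

They conjectured that every admissible pair has a normalization of this kind, and left its value open. Klys \cite{Klys} treated central extensions of $C_2^n$ by $C_2$, and proposed $r^{\omega(d)}$ in general. For generalized dihedral $G'$ the question is about class groups, and is answered by Fouvry--Kl\"uners \cite{FK} and Smith \cite{Smith}.

The mean can be misleading, since it may be carried by rare fields having an unusual extension with Galois group some quotient of $G'$. To account for this, put
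\[
\Omega=\{(x,y)\in C\times G' : xy=yx\},
\]
the set of possible pairs (inertia, Frobenius) at a ramified prime. Let $\mathcal P$ be the set of probability measures on $\Omega$ invariant under conjugation and under $(x,y)\mapsto(x,yx)$. Throughout, $N$ runs over the normal subgroups of $G'$ contained in $G$. Let $\mu_N$ be the image of $\mu$ modulo $N$, let $H$ be Shannon entropy, and define
\[
h_N(\mu)=H(\mu_N)-\log|G'/N|,\qquad h=h_{\{1\}}.
\]
These functions are concave, and $h_G=0$. Call $\mu$ \emph{feasible} if $h_N(\mu)\ge0$ for all $N$, and \emph{strictly feasible} if $h_N(\mu)>0$ for all $N\ne G$. Put
\[
\lambda=\max_{\mu\text{ feasible}}h(\mu),\qquad \sigma=\max_{\mu\in\mathcal P}\min_N h_N(\mu)\le0 .
\]
The unconstrained maximum of $h$ is $\log r$, attained only by the uniform measure.

Finally put $C^+=\{1\}$ and $C^-=C$. Let $\mathcal B(G')\subset H^2(G',\F_2)$ be the group of central extensions in which elements of $C$ lift to involutions and pairs in $\Omega$ lift to commuting pairs (compare \cite{Wood}). Set
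\[
A^\pm=\frac{2\,|C^\pm|\,|\mathcal B(G')|}{|G'^{\,\mathrm{ab}}|}.
\]
Our main results are the following.

\begin{thm}\label{thm:typical}
Let $(G',G)$ be an admissible pair of finite $2$-groups.
\begin{enumerate}
\item If no measure is feasible, then $f(d)=0$ for almost all $d$.
\item Otherwise, for each $\varepsilon>0$, we have $f(d)\le e^{(\lambda+\varepsilon)\omega(d)}$ for almost all $d$.
\item If some measure is strictly feasible, then $\log f(d)/\omega(d)\to\lambda$ in probability.
\item If the uniform measure is strictly feasible, then $f(d)/r^{\omega(d)}\to A^\pm$ in probability.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:count}
For every admissible pair of finite $2$-groups,
\[
\#\{d\in\mathcal D_X^\pm : f(d)>0\}=X(\log X)^{e^\sigma-1+o(1)}.
\]
\end{thm}

\begin{cor}\label{cor:abstract}
For every finite $2$-group $G$ there is an explicit $b(G)\in(0,1]$ such that the number of $d\in\mathcal D_X^\pm$ for which $\Q(\sqrt d)$ has an everywhere unramified $G$-extension is $X(\log X)^{b(G)-1+o(1)}$.
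\end{cor}

\begin{cor}\label{cor:inv}
If the finite $2$-group $G$ is generated by involutions, then $\log f(d)/\omega(d)\to\lambda$ in probability for the pair $(G\times C_2,G)$.
\end{cor}

For example, when $G=C_2^3\wr C_2$ in Corollary \ref{cor:inv} we have $r=37$, but $e^\lambda=35.95\ldots$. Theorem \ref{thm:typical} gives no lower bound when there is a feasible measure but no strictly feasible one. This boundary case contains $(D_4,C_4)$, where $f$ vanishes with a probability strictly between $0$ and $1$.

The theorems rest on an equidistribution result for the Frobenius elements at all ramified primes at once (Proposition \ref{prop:equi}). It is precise enough to detect events of probability a negative power of $\log X$. We write these elements as words in the inertia generators, following Koch \cite{Koch} and Morishita \cite{Mor}; the limiting law is in the spirit of Boston and Ellenberg \cite{BE}. The use of cubes of primes and their governing fields is due to Smith \cite{Smith}. Repeated Cauchy--Schwarz on such cubes, and the idea of reaching a symmetric term through quartic symbols on a cube of one dimension less, appear in \cite{KPS}. The formula for $\lambda$ has the shape of the free energy in Derrida's generalized random energy model \cite{Der}.

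\section{Counting $2$-group extensions}

Subgroups of pro-$2$ groups are closed, $[a,b]=aba^{-1}b^{-1}$, and $\gamma_k$ denotes the lower central series. For a normal subgroup $R$ of $P$ we write $R_2=[P,R]R^2$.

\begin{lem}\label{lem:haar}
Let $P$ be a pro-$2$ group generated by $g_1,\dots,g_n$, let $R$ be normal in $P$, and let $p_i\in\Z$. If $y_1,\dots,y_n,c$ are independent and Haar distributed on cosets of $R$, then $c^{-2}\prod_i g_i^{-p_i}y_ig_iy_i^{-1}$ is Haar distributed on a coset of $R_2$.
\end{lem}

\begin{proof}
Put $R_1=R$ and $R_{j+1}=[P,R_j]R_j^2$. Multiplying $y_i$ by $s_i\in R_j$ and $c$ by $s_0\in R_j$ multiplies the product by $s_0^2[s_0,c]\prod_i[s_i,g_i]$ modulo $R_{j+2}$. The last factor is uniform on the image of $[P,R_j]$ in $R_{j+1}/R_{j+2}$, and $s_0^2$ is uniform modulo that image. Now induct on $j$.
\end{proof}

\subsection{A presentation}
Let $\cG$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\infty$ and the primes up to $X$. For odd $p\le X$ choose a generator $x_p$ of an inertia group, multiplying $p^{1/4}$ by a fixed $\sqrt{-1}$. Choose $\tau_1,\tau_2$ in an inertia group at $2$ which generate $\Gal(\Q(\zeta_8)/\Q)$. These elements generate $\cG$ minimally. Let $F$ be the free pro-$2$ group on them.

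Choose words $y_p,w,c\in F$ representing Frobenius at $p$, Frobenius at $2$ (in the chosen decomposition groups), and complex conjugation. The kernel of $F\to\cG$ is normally generated by
\[
r_p=x_p^{-p}y_px_py_p^{-1}\quad\text{and}\quad c^2 .
\]
This is the usual presentation \cite[Ch.~11]{Koch}. The relation at $2$ is redundant because $H^2(\cG,\F_2)$ embeds in $\mathrm{Br}(\Q)$. A superscript $t$ denotes the quotient by $\tau_1$ and $\tau_2$.

\begin{prop}
The words can be chosen so that $\prod_pr_p=c^2$ in $F^t$, the product being in increasing order.
\end{prop}

\begin{proof}
Let $R=\ker(F^t\to\cG^t)$. A character of $R/R_2$ gives a class in $H^2(\cG^t,\F_2)$. Its local invariants are the values of the character on the $r_p$ and on $c^2$, and are zero at all other places, including $2$. Their sum vanishes, so $c^{-2}\prod r_p\in R_2$. By Lemma \ref{lem:haar} we can alter the words by elements of $R$ to make this product trivial. Such elements lift to $\ker(F\to\cG)$.
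\end{proof}

We fix such words from now on.

\subsection{Boxes}
Let $\cL=\log\log X$. Fix a small $\epsilon>0$ and put $X_0=\exp((\log X)^{\exp(-4/\epsilon)})$. A quantity is \emph{negligible} if it is $O(\exp(-(\log X)^{a}))$ for some fixed $a>0$. It remains so after multiplication by $\exp(\cL^{O(1)})$. Only finitely many groups enter the argument, and $D_0$, $K_0$ denote constants which are large in terms of them.

Cut $(X_0,\infty)$ into intervals of ratio $1+(\log X)^{-10}$. A \emph{box} is a product $I_1\times\dots\times I_n$ of distinct sets in increasing order. Each $I_i$ is either one odd prime up to $X_0$ (then $i$ is \emph{small}) or the set of primes in one interval (then $i$ is \emph{large}). We identify $(p_1,\dots,p_n)$ with the discriminant $d=\pm p_1\cdots p_n$, and write $\E$ for the mean over the box. Let $n_0$ be one plus the number of small indices. The constant in $e^{O(n_0)}$ will never depend on $\epsilon$.

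We use the following consequence of the main results of Lemke Oliver and Smith \cite[\S1.2]{LOS}. For each $\epsilon_0>0$ there is a set of exceptional Galois fields of degree at most $D_0$, with $O(\Delta^{2\epsilon_0})$ members of discriminant at most $\Delta$, having this property. If $E$ is any other nontrivial Galois field of degree at most $D_0$, and $\chi$ is a faithful irreducible character of $\Gal(E/\Q)$, then
\[
\sum_{p\le T}\chi(\mathrm{Frob}_p)\ll Te^{-a\sqrt{\log T}}\qquad\text{for }T\ge(\log|\mathrm{disc}\,E|)^{2+D_0/2\epsilon_0},
\]
where $a=a(\epsilon_0,D_0)>0$.

\begin{lem}\label{lem:boxes}
All but $O(X(\log X)^{-2})$ elements of $\mathcal D_X^\pm$ lie in \emph{good} boxes. These are the boxes on which $|d|\le X$, which have $n\le10\cL$ and $n_0\le\epsilon\cL+1$, and which satisfy:
\begin{itemize}
\item[(C)] Draw at most four random primes from each $I_i$. Outside an event of negligible probability, every Galois field of degree at most $D_0$ unramified outside $2\infty$ and these primes has equidistributed Frobenius classes on each large $I_i$, with negligible error.
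\end{itemize}
\end{lem}

\begin{proof}
Standard estimates dispose of the $d$ with $\omega(d)>10\cL$, with two primes in one interval, or in a box crossing $X$. Let $\omega_0(d)$ count the prime factors up to $X_0$. Then $\sum_{|d|\le X}e^{4\omega_0(d)/\epsilon}\ll X\log X$, which gives the bound on $n_0$.

For a field $E$, write the product of its odd ramified primes as $M=M'M''$, where $M'$ collects the primes up to $X_0$. Call $E$ \emph{bad} if it is exceptional and $M>(\log X)^{10}$. For small $\epsilon_0$ there are $O(T^{1/4})$ bad fields with $M\le T$. Fields with $M\le(\log X)^{10}$ are covered by \cite{LO}, \cite{Stark} and Siegel's theorem. So a field as in (C) with no bad subfield has the required equidistribution.

The number of $d$ divisible by $M$ for some bad field is $O(X(\log X)^{-7})$. By Markov's inequality, all but $O(XX_0^{-1/8})$ of the others satisfy
\[
\sum_{E\text{ bad},\ M'\mid d}(M'')^{-1/2}\le X_0^{-1/8}.
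\]
This sum depends only on the box. It bounds the probability that some bad field is unramified outside $2\infty$ and the drawn primes.
\end{proof}

\subsection{Assignments}
From now on we work in a good box. Let $F_n$ be the free pro-$2$ group on $x_1,\dots,x_n,\tau_1,\tau_2$. Each $d$ gives a map $F\to F_n$ which sends $x_{p_i}$ to $x_i$ and kills the other $x_p$. Write $y_i,w,c$ for the images of $y_{p_i},w,c$; these depend on $d$. In $F_n^t$ we have
\begin{equation}\label{eq:word}
\prod_i x_i^{-p_i}y_ix_iy_i^{-1}=c^2 .
\end{equation}
Let $m_{ij}$ and $\rho_j$ be the exponents modulo $2$ of $x_j$ in $y_i$ and in $c$. Then $\rho_j\equiv(p_j-1)/2$, and for $i\ne j$
\begin{equation}\label{eq:QR}
(-1)^{m_{ij}}=\left(\frac{p_i}{p_j}\right),\qquad m_{ij}+m_{ji}=\rho_i\rho_j .
\end{equation}

An \emph{assignment} in a pro-$2$ group $Q$ is a tuple $g=(g_i)$ with $g_i^2=1$. It gives a map $F_n^t\to Q$, and we write $y_i(g)$ and $c(g)$ for the images of $y_i$ and $c$. By \eqref{eq:word}, it defines a homomorphism $\cG\to Q$ exactly when each $y_i(g)$ commutes with $g_i$. Thus $f(d)$ counts the generating assignments $g\in C^n$ which have this property and satisfy $c(g)\in C^\pm$.

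A \emph{type} of $Q$ is an orbit of commuting pairs $(x,y)$, with $x^2=1$, under conjugation and $(x,y)\mapsto(x,yx)$. A homomorphism has a type $\Omega_i\ni(g_i,y_i(g))$ at each index. Its \emph{profile} is the average over $i$ of the uniform measures on the $\Omega_i$.

\section{Bounding the Error Term}

Let $F_n(k)$ be the lower $2$-central series of $F_n$, and let $\partial_j$ be the endomorphism killing $x_j$. The \emph{$j$-shadow} of $d$ consists of the elements $\partial_jy_i$ $(i\ne j)$, $\partial_jw$, $\partial_jc$ modulo $F_n(K_0)$, and the residues $p_i\bmod 2^{K_0}$ $(i\ne j)$. It does not depend on $p_j$. For a set $J$ of indices, a \emph{$J$-cell} is a fibre of the $j$-shadows, $j\in J$. There are $\exp(\cL^{O(1)})$ cells.

Put $B_U=\bigcap_{j\in U}\ker\partial_j$. By Higman's lemma \cite[Ch.~3]{Neu}, this group is generated by the iterated commutators of conjugates of the $x_j^{\pm1}$, $j\in U$, in which every $j\in U$ occurs. If $d,d'$ lie in one $J$-cell, then modulo $F_n(K_0)$
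\begin{equation}\label{eq:brunn}
y_i(d')y_i(d)^{-1}\in B_{J\setminus\{i\}},\qquad c(d')c(d)^{-1}\in B_J .
\end{equation}
To see this, apply the operators $u\mapsto u\,\partial_j(u)^{-1}$ in turn.

Our basic estimate involves the following data, all of bounded size:
\begin{itemize}
\item a ring $\Lambda=\Z/2$ or $\Z/4$;
\item a nonempty set $J$ of large indices, a large index $q\notin J$, and $J^+=J\cup\{q\}$;
\item a surjection $\psi:F_n\to\Delta$ killing $x_j$ for $j\in J^+$, and elements $\delta_j\in\Delta$ for $j\in J^+$.
\end{itemize}
Let $\mathcal S$ be the set of $d$ for which $\psi$ defines a homomorphism on $\cG$, and $\psi(y_j)=\delta_j$ and $p_j=1$ in $\Lambda$ for all $j\in J^+$. It is a union of $J^+$-cells.

Take the free $\Lambda$-algebra on letters $t_{j,\delta}$, with $j\in J$ and $\delta\in\Delta/\langle\delta_j\rangle$, and kill all monomials which repeat an index $j$. Let $\mathfrak a$ be the ideal generated by the letters, and $T$ the span of the monomials containing every $j$. The group $\Delta$ permutes the letters. The Lie elements of $T$ form a $\Delta$-stable direct summand, since they project isomorphically onto the monomials beginning with a fixed index.

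Write $t_j=t_{j,1}$. Define $\phi:F_n\to(1+\mathfrak a)\rtimes\Delta$ by $x_j\mapsto1+t_j$ for $j\in J$, and by $\psi$ on the other generators. For $d\in\mathcal S$ let $\theta(d)\in T$ be the top component of $\phi(y_q)\delta_q^{-1}$.

\begin{prop}\label{prop:cancel}
Let $\ell:T\to\mathbb C^*$ be a $\delta_q$-invariant character which is nontrivial on Lie elements. For $j\in J^+$ let $\Phi_j$ be a function on the box, bounded by $1$ and independent of $p_j$. Then $\E\big[1_{\mathcal S}\,\ell(\theta)\prod_j\Phi_j\big]$ is negligible.
\end{prop}

\begin{proof}
We may restrict to one $J^+$-cell. Fix the $p_i$ with $i\notin J^+$. A \emph{cube} $\mathbf C$ is a choice of $p_j^0,p_j^1\in I_j$ for each $j\in J$. Coincidences among drawn primes have negligible probability, and we ignore them. Define $\phi_{\mathbf C}$ on $F$ by $x_{p_j^0}\mapsto1+t_j$ and $x_{p_j^1}\mapsto1-t_j$, and by $\psi$ on the other generators. It does not depend on $p_q$.

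For any word $u$ and any nonempty $U\subset J$, the part of $\phi_{\mathbf C}(u)$ involving exactly the indices $U$ is the alternating sum of the corresponding parts over a $U$-face of $\mathbf C$. Hence parts which are constant on the cube cancel.

Suppose all vertices of $\mathbf C$ have the $q$-shadow of our cell. Then $\phi_{\mathbf C}$ sends $c$ and the $y_{p_i}$, $i\notin J^+$, into $\Delta$. It sends $y_{p_j^0}$ and $y_{p_j^1}$ to $\delta_j$ up to monomials containing $j$, so their images commute with $t_j$. All the relations therefore hold, and $\phi_{\mathbf C}$ factors through $\cG$. If the other shadows are also those of our cell, then $\phi_{\mathbf C}(y_{p_q})=(1+\Theta)\delta_q$, where $\Theta$ is the alternating sum of $\theta$ over $\mathbf C$.

Define $s\big(u(1+\Theta)\delta_qu^{-1}\big)=\ell(\Theta)$ for $u\in1+\mathfrak a$ and $\Theta\in T$, and $s=0$ elsewhere. This is well defined: comparing top components shows that $\Theta$ is determined modulo $(\delta_q-1)T$. Moreover $s((1+\Theta)\gamma)=\ell(\Theta)s(\gamma)$.

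Apply Cauchy--Schwarz in each $p_j$, $j\in J$. This bounds a power of our mean by
\[
\E_{p_q}\E_{\mathbf C}\ a(\mathbf C)\,s(\phi_{\mathbf C}(y_{p_q}))\prod_{j\in J}a_j(p_q,\mathbf C).
\]
Here $|a|\le1$, and $a$ is supported on cubes with the correct $q$-shadow. The indicator $a_j$ records the $j$-shadow, so it is independent of $(p_j^0,p_j^1)$.

Apply Cauchy--Schwarz a second time, now in these pairs. This removes the $a_j$ and leaves, for each $p_q$, a nonnegative mean over configurations of $2^{|J|}$ cubes $\mathbf C'$. By positivity we may add the same means with $s$ replaced by its $\Delta$-conjugates. It remains to show that
\[
\Psi(\gamma)=\sum_{\delta\in\Delta}\prod_{\mathbf C'}s\big(\delta\phi_{\mathbf C'}(\gamma)\delta^{-1}\big),
\]
with half of the factors complex conjugated, has negligible mean over $\gamma=y_{p_q}$.

Now $\Psi$ is a class function on a quotient of $\cG$ of bounded order. By (C) it suffices to show that each term has mean zero on $\cG$. Take a Lie element $\Theta$ with $\ell(\delta\Theta)\ne1$. Form the corresponding product of commutators of conjugates of inertia generators, using only primes of one cube $\mathbf C'$. This element maps to $1+\Theta$ under $\phi_{\mathbf C'}$, and to $1$ for every other cube. Translation by it multiplies the term by a constant different from $1$.
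\end{proof}

\begin{prop}\label{prop:upper}
Let $Q$ be a finite $2$-group. The mean number of surjections to $Q$ with types $\Omega_1,\dots,\Omega_n$ is at most $e^{O(n_0)}\prod_i(|\Omega_i|/|Q|)$. Hence the mean number with profile $\nu$ is at most $e^{O(n_0)}e^{n(H(\nu)-\log|Q|)}$.
\end{prop}

\begin{proof}
Call a conjugacy class \emph{frequent} if it is the inertia class of at least $K_0$ large indices, and reserve $K_0$ such indices for each. Call the other large indices of frequent class \emph{free}. Only $O(n_0)$ indices are not free.

Let $M$ be the subgroup generated by the frequent classes, and put $Q_k=Q/\gamma_{k+1}M$. Let $\Omega_{i,k}$ be the image of $\Omega_i$. Let $N_k$ count the surjections $\cG\to Q_k$ with the prescribed inertia classes and with type $\Omega_{i,k}$ at each free $i$. We show by induction that
\[
\E N_k\le e^{O(n_0)}\prod_{i\text{ free}}\frac{|\Omega_{i,k}|}{|Q_k|}.
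\]
For $k=0$ there are $e^{O(n_0)}$ assignments, all trivial at the free indices, and (C) gives the claim.

Let $k\ge1$ and $\Delta=Q/M$. The group $A=\gamma_kM/\gamma_{k+1}M$ is an $\F_2[\Delta]$-module. Fix an assignment $g$ in $Q_k$. Fix also all the $y_i(g)$ modulo $A$, say $y_i(g)=z_i\hat y_i$ with $z_i\in A$, at values which can occur in $N_k$. Let $\delta_i$ be the image of $\hat y_i$ in $\Delta$. The condition at a free $i$ is invariant under conjugation by $A$. So it expands in $\delta_i$-invariant characters $\xi_i(z_i)$.

Suppose some $\xi_q$ is nontrivial. Choose a set $J$ of $k$ reserved indices such that $\xi_q$ is nontrivial on a commutator of conjugates of the $g_j$, $j\in J$. By \eqref{eq:brunn}, on a $J^+$-cell all $y_i(g)$ are constant modulo $A$, and $z_i$ is constant for free $i\ne q$. Also $\xi_q(z_q)$ is a constant times $\ell(\theta)$, where $\Lambda=\Z/2$. On Lie elements $\ell$ is given by substituting $\delta g_j\delta^{-1}\in M/\gamma_2M$ for $t_{j,\delta}$ and applying $\xi_q$. This is well defined because $\delta_j$ fixes $g_j$ in $M/\gamma_2M$. So the term is negligible by Proposition \ref{prop:cancel}.

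Finally sum the term of the trivial character over the lifts $g$ of an assignment in $Q_{k-1}$. Each free index contributes $|\Omega_{i,k}|/(|\Omega_{i,k-1}||A|)$, and every other index at most $|A|$. This completes the induction. The last statement follows from the entropy bound for multinomial coefficients.
\end{proof}

\section{Balanced characters}

Let $W$ be the free pro-$2$ product of $r$ groups of order $2$. We call its generators \emph{colours}. Put $W_k=\gamma_kW$, $L_k=W_k/W_{k+1}$ and $V=L_1$. Each $L_k$ is an $\F_2$-space spanned by brackets of colours, and $L_2=\wedge^2V$. For $k\ge2$ squaring gives a linear map $\pi:L_k\to L_{k+1}$ which commutes with brackets. For a colour $v$ the identity $[v^2,u]=1$ gives $[v,[v,u]]=\pi[v,u]$.

Let $\ff$ be the free Lie algebra on the colours over $\F_2$. We need the following presentation; compare \cite{VV}.

\begin{lem}\label{lem:lie}
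The kernel of the surjection $\ff_{\ge2}[\pi]\to\bigoplus_{k\ge2}L_k$ is the ideal $I$ of $\ff[\pi]$ generated by the elements $[v,[v,u]]+\pi[v,u]$, with $v$ a colour and $u\in\ff$.
\end{lem}

\begin{proof}
The graded ring of $\Z_2[[W]]$ for its maximal ideal is $\mathcal A=\F_2[\pi]\langle X_v\rangle/(X_v^2+\pi X_v)$, which is free over $\F_2[\pi]$. It suffices to show that $\ff[\pi]/I\to\mathcal A$ is injective. Since $\mathcal A$ has no $\pi$-torsion, it is enough to do so modulo $\pi$.

Let $\mathfrak l=\ff[\pi]/(I,\pi)$. The $v^2$ are central in the enveloping algebra $U(\mathfrak l)$. By Poincar\'e--Birkhoff--Witt, $\mathfrak l$ embeds in $U(\mathfrak l)/(v^2)$. This embedding factors through $\mathcal A/\pi$.
\end{proof}

Fix $\eta>0$ and suppose $n\ge\eta\cL$. Give each index a colour $v_i$, using each colour at least $\eta n$ times. We take $\epsilon$ small in terms of $\eta$. Let $g_i$ be a Haar random conjugate of $v_i$, let $e_i$ be a random bit, and put
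\[
Y_i=y_i(g)g_i^{e_i},\qquad Y_\infty=c(g).
\]
By \eqref{eq:word},
\begin{equation}\label{eq:rel}
\prod_i[g_i,Y_i]=Y_\infty^2 .
\end{equation}

Fix $k\ge1$. A \emph{datum} $D=(g,\hat Y)$ consists of conjugates $g_i$ of the $v_i$ and elements $\hat Y_1,\dots,\hat Y_n,\hat Y_\infty$, all modulo $W_{k+1}$. Its \emph{orbit} is obtained by conjugating each pair $(g_i,\hat Y_i)$ separately. It is \emph{rich} if each colour has at least $\eta n$ indices with $\hat Y_i=1$. Let $\bar c\in V$ be the image of $\hat Y_\infty$.

Condition on $g$, and let $\mathcal E$ be the event that $Y_i=z_i\hat Y_i$ with $z_i\in L_k$ for $i=1,\dots,n,\infty$. For linear forms $\xi=(\xi_1,\dots,\xi_n,\xi_\infty)$ on $L_k$ put
\[
S_\xi(D)=\E\big[1_{\mathcal E}\,(-1)^{\sum\xi_i(z_i)}\big].
\]
We will show that $S_\xi$ is small unless the sign is forced by \eqref{eq:rel}.

For a set $J$ of $k+1$ indices, let $\mathcal K_J$ be the space of tuples $(a_j)_{j\in J}$ with $\sum_j[x_j,a_j]=0$, where $a_j$ is a multilinear Lie polynomial over $\F_2$ in the $x_i$, $i\in J\setminus\{j\}$. The equation says that $\sum x_ja_j$ is invariant under cyclic rotation of monomials. So any one $a_q$ determines the others.

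We evaluate Lie polynomials in $\bigoplus L_k$ by $x_i\mapsto v_i$. Call $\xi$ \emph{balanced} if $\sum_j\xi_j(a_j)=0$ on $\mathcal K_J$ for every set $J$ of $k+1$ large indices.

If $a=\sum_xx\,a_x$ is a Lie polynomial written in the free associative algebra, and $a_x$ acts by $\mathrm{ad}$, then
\begin{equation}\label{eq:fox}
[a,a']=\sum_x[x,a_x\cdot a'].
\end{equation}
In particular every multilinear bracket occurs as $a_q$ in an element of $\mathcal K_J$. Replacing $q$ by another index of the same colour, we see that for balanced $\xi$ there is a linear form $\Xi$ on $V\otimes L_k$ with $\xi_i=\Xi(v_i\otimes\cdot)$ for all large $i$. So there are only $e^{O(n_0)}$ balanced characters.

We also need the linearization of \eqref{eq:word}. Suppose that $d,d'$ have the same $p_i$ modulo $2^{K_0}$, and that the ratios in \eqref{eq:brunn} lie in $F_n^t(k)$, with classes $\dot y_i$ and $\dot c$ in the associated graded group. Then
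\begin{equation}\label{eq:lin}
\sum_i[x_i,\dot y_i]=\Big[\sum_i\rho_ix_i,\dot c\Big]+\pi\dot c .
\end{equation}
By \cite{Lab}, this graded group is the direct sum of the span of the $\pi^jx_i$ and the free $\F_2[\pi]$-module on the Lie polynomials of degree at least $2$.

\begin{lem}\label{lem:unbal}
If $\xi$ is not balanced then $S_\xi(D)$ is negligible. This remains true with conditions $p_i\in I_i'$ inserted, for any sets $I_i'\subset I_i$. Consequently, given $g$,
\begin{equation}\label{eq:crude}
\mathrm{Prob}\big(Y\equiv\hat Y\bmod W_{k+1},\ p_i\in I_i'\text{ for all }i\big)\le\frac{e^{O(n_0)}}{|W/W_{k+1}|^{n}}\prod_i\frac{|I_i'|}{|I_i|}+\text{negligible}.
\end{equation}
\end{lem}

\begin{proof}
Take $J$ witnessing that $\xi$ is not balanced, and $q\in J$. On a $J$-cell, \eqref{eq:brunn} shows that $1_{\mathcal E}$ and the $z_i$ with $i\notin J$ are constant. By \eqref{eq:lin}, $(\dot y_j)_{j\in J}$ lies in $\mathcal K_J$. So the sign is a constant times a nontrivial character of $\dot y_q$. Apply Proposition \ref{prop:cancel} to $J\setminus\{q\}$, with $\Delta=1$.

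For \eqref{eq:crude}, drop the conditions on $Y_i$ at $\infty$, at the small indices, and at one large index of each colour. No nonzero character supported on the remaining indices is balanced. Now induct on $k$.
\end{proof}

For the rest of this section $k\ge2$ and $\xi$ is balanced. Put $\kappa=\xi_\infty+\Xi(\bar c\otimes\cdot)$. For a colour $v$, let $Z_v$ be the set of $z\in L_k$ such that $vz$ is conjugate to $v$ modulo $W_{k+1}$. It contains $[v,L_{k-1}]$, so the $Z_v$ span $L_k$. Consider two conditions.
\begin{itemize}
\item[(T)] $\xi_i=\Xi(v_i\otimes\cdot)$ for small $i$ too, and $\kappa(z)=\Xi(v\otimes z)$ for all colours $v$ and all $z\in Z_v$.
\item[(S)] If $k\ge3$, the form $\beta(v\otimes u)=\Xi(v\otimes\pi u)+\kappa([v,u])$ vanishes on $V\otimes L_{k-1}$.
\end{itemize}

\begin{prop}\label{prop:classify}
If (T) and (S) hold, there is a linear form $b$ on $L_{k+1}$ such that
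\[
\xi_i(z)=b([v_i,z]),\qquad\xi_\infty(z)=b([\bar c,z]+\pi z).
\]
\end{prop}

\begin{proof}
For $a,a'\in\ff$ of total degree $k+1$ put $B(a,a')=\sum_v\Xi(v\otimes a_v\cdot a')$. Directly from the definition,
\[
B([a,a'],a'')=B(a,[a',a''])+B(a',[a,a'']).
\]
If $a$ and $a'$ are brackets, lift their letters to distinct large indices. Then \eqref{eq:fox} for $[a,a']$ and for $[a',a]$ gives an element of $\mathcal K_J$. So $B$ is symmetric.

We claim that $B$ is alternating. (This diagonal term is the $2$-torsion studied by Levine \cite{Lev}.) It suffices to take $a=[v,a']$, where $a'$ is a bracket. Let $u\in W$ represent $a'$, and put $u'=vuv$. Then $[v,uu']=[u',u]$, which represents $[a,a']$. So $[a,a']\in Z_v$. By (T), and then by (S) and \eqref{eq:fox},
\[
B(a,a)=\Xi(v\otimes[a',a])+B(a',[v,a])=\kappa([a',a])+\kappa([a',a])=0,
\]
where we used $[v,a]=\pi a$ in $\bigoplus L_k$.

Thus $B$ is a $2$-cocycle on a free Lie algebra, and $B(a,a')=b([a,a'])$ for a linear form $b$ on $\ff_{k+1}$. Extend $b$ to the degree $k+1$ part of $\ff_{\ge2}[\pi]$ by $b(\pi z)=\kappa(z)$. By (S) we have $b([v,z])=\Xi(v\otimes z)$ for all $z$ of degree $k$. So $b$ kills $[V,I_k]+\pi I_k$. By (T) it kills the generators of $I$ of degree $k+1$. By Lemma \ref{lem:lie} it descends to $L_{k+1}$.
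\end{proof}

The same argument runs in each multidegree of the free Lie algebra on $x_1,\dots,x_n$. If some letter has degree one there is no diagonal term. So for every balanced $\xi$,
\begin{equation}\label{eq:multi}
\sum_i[x_i,a_i]=0\ \Longrightarrow\ \sum_i\Xi(v_i\otimes a_i)=0\qquad\text{in such multidegrees.}
\end{equation}

\begin{lem}\label{lem:twist}
If (T) fails, the mean of $|S_\xi|$ over a rich orbit is at most $e^{O(n_0)}2^{-\eta n/2}|W/W_k|^{-n}$.
\end{lem}

\begin{proof}
Absorb $e_j$ into $m_{jj}$. Let $j$ be a large index of colour $v$ with $\hat Y_j=1$, and let $z\in Z_v$. Replacing $g_j$ by $g_jz$ preserves the orbit and the event $\mathcal E$. It adds $m_{ij}z$ to $z_i$, and $\rho_jz$ to $z_\infty$.

On $\mathcal E$ we have $\sum_im_{ji}v_i=0$. So \eqref{eq:QR} gives $\sum_im_{ij}v_i=\rho_j(\bar c+v)$. The exponent $\sum\xi_i(z_i)$ therefore changes by
\[
\rho_j\big(\kappa(z)+\Xi(v\otimes z)\big)+\sum_{i\text{ small}}m_{ij}\big(\xi_i(z)+\Xi(v_i\otimes z)\big).
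\]
So the sign is multiplied by $\chi(p_j)$, where $\chi$ is a quadratic character ramified only at $2$ and the small primes. Since (T) fails, we can choose $v$ and $z$ so that $\chi$ is nontrivial.

There are $n'\ge\eta n-n_0$ such indices $j$. Average over the $2^{n'}$ ways of making these replacements. By Parseval, the mean of $|S_\xi|^2$ is at most the sum, over all values of $(\chi(p_j))_j$, of the squared probability that $\mathcal E$ holds and these values occur. By \eqref{eq:crude} and (C), each such probability is at most $e^{O(n_0)}2^{-n'}|W/W_k|^{-n}$.
\end{proof}

\begin{lem}\label{lem:quartic}
If (T) holds and (S) fails, then $|S_\xi(D)|\le e^{O(n_0)}2^{-\eta n/2}|W/W_k|^{-n}$.
\end{lem}

\begin{proof}
Split the mean according to $(\rho_i)$. By \eqref{eq:crude} we may assume that each colour has at least $k$ large indices with $p_i\equiv1\pmod4$. Choose a set $J$ of $k\ge3$ of these, and $j_0\in J$, such that $\beta(v_{j_0}\otimes u)\ne0$ for a multilinear bracket $u$ in $J\setminus\{j_0\}$. Choose $q\in J\setminus\{j_0\}$. We show that each $J$-cell contributes a negligible amount.

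Use the construction of Section 3 with $\Lambda=\Z/4$, $\Delta=\Gal(\Q(\sqrt{-1})/\Q)$ and all $\delta_j=1$. There are two letters $t_j,t_j'$ for each $j\in J$. Let $\theta_j(d)$ be the component of $\phi(y_j)$ involving exactly the indices $J\setminus\{j\}$. Let $s_0$ be the substitution $t_j'\mapsto t_j$, which corresponds to killing $\tau_1,\tau_2$. For $l\in J$ let $s_l$ be the same substitution, except that $t_l'\mapsto-t_l$. Refine the cell by fixing $s_0\theta_q$ modulo $2$.

\emph{Step 1: the sign on a refined cell.} Compare two of its points. By \eqref{eq:brunn} and \eqref{eq:lin} in degree $k-1$, the classes $\dot y_j$ in that degree are determined by $\dot y_q=0$. So all the ratios lie in $F_n^t(k)$, and $1_{\mathcal E}$ is constant.

In degree $k$ we have $\dot y_i=a_i+\pi b_i$, where $a_i$, $b_i$ and $\dot c$ are Lie polynomials. Here $b_i=0$ for $i\notin J$, and for $l\in J$ the change in $s_0\theta_l$ is $2b_l$. Equation \eqref{eq:lin} splits into
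\[
\sum_i[x_i,a_i+\rho_i\dot c]=0,\qquad\dot c=\sum_{l\in J}[x_l,b_l].
\]
Every term of the first equation has degree $k+1$ and contains all $k$ letters of $J$, so \eqref{eq:multi} applies. Hence $\sum\xi_i(z_i)$ changes by $\sum_l\beta(v_l\otimes b_l)$.

Lift $\beta(v_l\otimes\cdot)$ to a $\Z/4$-linear form $\beta_l$ on all multilinear polynomials in $J\setminus\{l\}$. On the refined cell the sign is then a constant times $\prod_l\sqrt{-1}^{\,\beta_l(s_0\theta_l)}$.

\emph{Step 2: reciprocity.} Let $\mathbf C$ be a cube in all $k$ coordinates of $J$ which lies in the cell. Let $\Theta_j$ be the alternating sum of $\theta_j$ over $\mathbf C$, and let $T$ be the top part in the indices $J$. As in Proposition \ref{prop:cancel}, $\phi_{\mathbf C}$ factors through $\cG$ modulo $1+T$. Modulo $1+T$ it also sends $c,w,\tau_1,\tau_2$ into $\Delta$.

The obstruction to lifting this homomorphism lies in $H^2(\Q,T)$. Applying $s_l$ and taking the coefficient of a monomial is a $\Delta$-equivariant map $T\to\mu_4$. We obtain a class in $\mathrm{Br}(\Q)[4]$. It is trivial at $2$, at $\infty$, and at the unramified primes.

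At a prime $p$ of $\mathbf C$ its invariant is the corresponding coefficient of $\phi_{\mathbf C}(r_p)$, up to a sign which is independent of $p$ by our normalization of $x_p$. The two primes with index $j$ together contribute $[\Theta_j,t_j]$. The invariants sum to zero, so
\[
\sum_{j\in J}[s_l\Theta_j,t_j]=0 .
\]
By cyclic invariance, $s_0\Theta_l=s_l\Theta_l=\rot_l(s_l\Theta_q)$. Here $\rot_l(Pt_lP')=P't_qP$ on monomials, and $\rot_q$ is the identity. Thus the product of the signs over a cube in the refined cell is $\ell(\Theta_q)$, where
\[
\ell(\Theta)=\prod_{l\in J}\sqrt{-1}^{\,\beta_l(\rot_ls_l\Theta)}.
\]

\emph{Step 3: cancellation.} By \eqref{eq:fox} there is a Lie polynomial $a$ in the $t_j$, $j\ne q$, with $\rot_{j_0}a=u$. Let $a'$ be obtained from $a$ by replacing $t_{j_0}$ with $t_{j_0}'$. Then $s_{j_0}(a-a')=2a$, while $s_0$ and the other $s_l$ kill $a-a'$. So $\ell(a-a')=-1$. The same holds for $\ell$ times any character which factors through $s_0$.

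By Cauchy--Schwarz, a power of the contribution of the refined cell is at most the mean of $\ell(\Theta_q)$ times the indicator that $\mathbf C$ lies in the refined cell. Fix one prime of each pair. At the opposite vertex, expand the condition on $s_0\theta_q$ in characters. Each resulting term is negligible by Proposition \ref{prop:cancel}.
\end{proof}

\section{Computing the Moments}

Let $\nu_k$ be the law of $(g,Y)$ modulo $W_{k+1}$. Let $\mathbf u_k$ be the uniform measure on data. Define $\nu_k^*$ to be $[W_2:W_{k+2}]\,\mathbf u_k$ on the data which satisfy \eqref{eq:rel} modulo $W_{k+2}$, and zero on the others.

\begin{prop}\label{prop:equi}
Fix $k$ and $\eta$, and let $\epsilon$ be small enough. Then, uniformly over rich orbits $\mathcal O$,
\[
\sum_{D\in\mathcal O}|\nu_k(D)-\nu_k^*(D)|=o(\mathbf u_k(\mathcal O)).
\]
\end{prop}

\begin{proof}
Let $k=1$. The mean $S_\xi$ vanishes if some $\xi_i(v_i)\ne0$, because of the bit $e_i$. It is negligible if $\xi$ is not balanced. Suppose $\xi$ is balanced, but $\xi_i(v_j)\ne\xi_j(v_i)$ for some small $i$ and large $j$. Given $(\rho_i)$ the mean then factors over the large indices, by \eqref{eq:QR}. The factor at $j$ is negligible by (C).

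In the remaining case $\xi_i=b([v_i,\cdot])$ for a linear form $b$ on $L_2$. By \eqref{eq:rel} the sign is then a function of $Y_\infty=\sum\rho_iv_i$, which is equidistributed in $V$. So all Fourier coefficients of $\nu_1$ and $\nu_1^*$ agree up to a negligible error.

Let $k\ge2$, and let $\bar D$ be the reduction of $D$ modulo $W_k$. By Fourier inversion,
\[
\frac{\nu_k(D)}{\mathbf u_k(D)}=|W/W_k|^{n+1}\sum_\xi S_\xi(D).
\]
By \eqref{eq:rel}, the characters of the form given in Proposition \ref{prop:classify} contribute $|L_{k+1}|\,\nu_{k-1}(\bar D)/\mathbf u_{k-1}(\bar D)$ if $D$ satisfies \eqref{eq:rel} modulo $W_{k+2}$, and zero otherwise. The same recursion gives $\nu_k^*$ from $\nu_{k-1}^*$. The orbit $\mathcal O$ maps onto a rich orbit with fibres of equal size, so induction handles these terms.

By Lemmas \ref{lem:unbal}, \ref{lem:twist} and \ref{lem:quartic}, all other characters together contribute at most $e^{O(n_0)}2^{-\eta n/2}$ on average over $\mathcal O$. This is $o(1)$ when $\epsilon$ is small.
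\end{proof}

Now let $(G',G)$ be admissible. Let $\mathcal H\subset H^2(G',\F_2)$ be the group of classes which split on $\langle x\rangle$ for all $x\in C$. For $\alpha\in\mathcal H$ and a type $\Omega_i\subset\Omega$, let $\alpha(\Omega_i)\in\F_2$ be the commutator of lifts of a pair in $\Omega_i$. Thus $\mathcal B(G')$ consists of the $\alpha$ which vanish on every type.

\begin{prop}\label{prop:types}
Suppose that $n\ge\eta\cL$, that each type in $\Omega$ occurs at least $\eta n$ times among $\Omega_1,\dots,\Omega_n$, and that $\epsilon$ is small. Then the mean number of homomorphisms to $G'$ with these types and with $c\mapsto C^\pm$ is
\[
\Big(\frac{|C^\pm|}{|G'^{\,\mathrm{ab}}|}\sum_{\alpha\in\mathcal H}(-1)^{\sum_i\alpha(\Omega_i)}+o(1)\Big)\prod_i\frac{|\Omega_i|}{|G'|}.
\]
\end{prop}

\begin{proof}
Send the colours to representatives of the $r$ classes in $C$. This gives a surjection $W\to G'$, with kernel $R$ say. Choose $k$ with $W_{k+1}\subset R_2$. Colour the index $i$ by the inertia class $C_i$ of $\Omega_i$. Let $\mathcal Y$ be the set of data for which $(g_i,Y_i)$ maps into $\Omega_i$ and $Y_\infty$ maps into $C^\pm$. The mean we want is $\nu_k(\mathcal Y)\prod|C_i|$, and
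\[
\mathbf u_k(\mathcal Y)\prod_i|C_i|=\frac{|C^\pm|}{|G'|}\prod_i\frac{|\Omega_i|}{|G'|}.
\]

The set $\mathcal Y$ is a union of orbits, and the types $(x,1)$ occur often. So, after decreasing $\eta$, the orbits which are not rich form an exponentially small part of $\mathcal Y$. By \eqref{eq:crude} and Proposition \ref{prop:equi} we may replace $\nu_k$ by $\nu_k^*$.

On $\mathcal Y$ we have $Y_\infty^2\in R_2$. The class $\varpi$ of $\prod[g_i,Y_i]$ in $(R\cap W_2)/R_2$ depends only on the types. By Lemma \ref{lem:haar}, $\nu_k^*(\mathcal Y)/\mathbf u_k(\mathcal Y)$ is zero if $\varpi$ is nontrivial, and otherwise equals
\[
[W_2:R_2]=|[G',G']|\cdot|(R\cap W_2)/R_2|.
\]
Transgression identifies the dual of $(R\cap W_2)/R_2$ with the kernel $\mathcal H$ of $H^2(G',\F_2)\to H^2(W,\F_2)$. Under this identification $\alpha(\varpi)=\sum\alpha(\Omega_i)$.
\end{proof}

Let $G'_2=G'\times_{G'/G}G'$. The pair $(G_2',G\times G)$ is admissible, with set of involutions $C\times C$. Let $A_2^\pm$ be its constant.

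\begin{lem}\label{lem:product}
If some measure is strictly feasible, then $A_2^\pm=(A^\pm)^2$.
\end{lem}

\begin{proof}
The centralizers $Z_G(x)$, $x\in C$, generate $G$. Otherwise they lie in some $N$ of index $2$ in $G$. Then $\mu_N$ has at most four atoms, so $h_N(\mu)\le0$ for every $\mu$.

Fix $x_0\in C$. Since $G'=G\rtimes\langle x_0\rangle$, we have $|G_2'^{\,\mathrm{ab}}|=|G'^{\,\mathrm{ab}}|^2/2$. The element $(x_0,x_0)$ generates a copy of $G'$ with each of $G\times1$ and $1\times G$. Restriction to these copies maps $\mathcal B(G_2')$ to $\mathcal B(G')^2$. It is onto, as one sees by pulling back along the projections.

Suppose $\alpha$ is in the kernel. Choose splittings over the two copies which agree on $(x_0,x_0)$. For $y\in Z_G(x)$, lifts of $(y,1)$ commute with lifts of all $(x,x')$, $x'\in C$, and hence with lifts of $1\times G$. Such $y$ generate $G$. So the two splittings combine, and $\alpha=0$.
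\end{proof}

Let $\mu\in\mathcal P$ have full support, and let $U$ be a neighbourhood of $\mu$. Give a type $\Omega_i$ the weight $\mu(\Omega_i)|G'|/|\Omega_i|$, and give a homomorphism the product of the weights of its types. Let $f_U(d)$ be the total weight of the homomorphisms to $G'$ with profile in $U$ and $c\mapsto C^\pm$. It vanishes unless $\pm d>0$. Given $\varepsilon>0$, if $U$ is small then these homomorphisms are surjective and have weights between $e^{-n(h(\mu)\pm\varepsilon)}$.

\begin{prop}\label{prop:moments}
Fix $\eta,\varepsilon>0$. If $U$, and then $\epsilon$, are small enough, then on good boxes with $n\ge\eta\cL$
\[
\E f_U=\frac{A^\pm}2+o(1),\qquad\E f_U^2\le\frac{A_2^\pm}2+o(1)+\sum_{N\ne G}e^{n(\varepsilon-h_N(\mu))}.
\]
\end{prop}

\begin{proof}
Multiply the formula of Proposition \ref{prop:types} by the weights and sum. We get an expectation over independent types with law $\mu$, whose profile lies in $U$ with probability $1-o(1)$. Every $\alpha$ vanishes on the types $(x,1)$. So if $\alpha\notin\mathcal B(G')$, the mean of $(-1)^{\sum\alpha(\Omega_i)}$ tends to zero. This gives the first moment.

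The second moment counts homomorphisms to $G_2'$. Let $\mu_2$ be $\mu\times\mu$ conditioned on the two Frobenius elements agreeing modulo $G$. Let $U_2$ be a small neighbourhood of $\mu_2$. The product of the two weights is the weight attached to $\mu_2$. So by the first part, the pairs with profile in $U_2$ contribute at most $A_2^\pm/2+o(1)$.

Consider any other pair, with image $Q$ and with profile $\nu$ as a surjection to $Q$. Its marginals $\mu',\mu''$ lie in $U$. By Goursat's lemma, $Q$ is a fibre product over $G'/N$ for some $N\le G$. So $|Q|=|G'||N|$, and the first coordinate modulo $N$ is a function of the second. Submodularity of entropy gives
\[
H(\nu)-\log|Q|\le h(\mu')+h(\mu'')-h_N(\mu').
\]
There are $n^{O(1)}$ profiles. So by Proposition \ref{prop:upper}, each $N\ne G$ contributes at most $e^{n(\varepsilon-h_N(\mu))}$.

If $N=G$ and $\mu'=\mu''=\mu$, equality holds only for $\nu=\mu_2$. By compactness, for small $U$ the left side is smaller than $2h(\mu)$ by a fixed amount whenever $\nu\notin U_2$. So these pairs contribute $o(1)$.
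\end{proof}

\section{Main results and implications}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
We may work in good boxes with $n\ge\cL/2$. Fix $\varepsilon>0$ and take $\epsilon$ small. By Proposition \ref{prop:upper} and Markov's inequality, for almost all $d$ the following holds for all $N$ and $\mu$: there are at most $e^{n(h_N(\mu)+\varepsilon)}$ surjections to $G'/N$ with profile $\mu_N$. So every profile counted by $f(d)$ has $h_N\ge-\varepsilon$ for all $N$, and occurs at most $e^{n(h+\varepsilon)}$ times. Letting $\varepsilon\to0$ gives (1) and (2), by compactness.

Let $\mu$ be strictly feasible and of full support. The event $\pm d>0$ has probability $1/2+o(1)$. So Proposition \ref{prop:moments} and Lemma \ref{lem:product} give
\begin{equation}\label{eq:conc}
\E\big(f_U-A^\pm1_{\pm d>0}\big)^2=o(1).
\end{equation}
Hence $f(d)\ge e^{n(h(\mu)-2\varepsilon)}$ for almost all $d$. By concavity such $\mu$ are dense among the feasible measures, as soon as one strictly feasible measure exists. This proves (3).

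For the uniform measure all weights are $1/r$. By Proposition \ref{prop:upper}, the profiles outside $U$ contribute $o(r^n)$ to $\E f$. So (4) follows from \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
In a good box, a profile $\mu$ occurs with probability at most $e^{O(n_0)}\min_Ne^{nh_N(\mu)}$, by Proposition \ref{prop:upper}. So $f>0$ with probability at most $e^{\sigma n}(\log X)^{O(\epsilon)}$.

Conversely take $\mu$ of full support with $\min_Nh_N(\mu)\ge\sigma-\varepsilon$, and suppose $n\ge e^\sigma\cL/2$. By Proposition \ref{prop:moments}, the probability that $f>0$ and $\pm d>0$ is at least
\[
(\E f_U)^2/\E f_U^2\gg e^{n(\sigma-2\varepsilon)}.
\]
The sum of $e^{\sigma\omega(d)}$ over odd fundamental discriminants with $|d|\le X$ has order $X(\log X)^{e^\sigma-1}$, and is dominated by $\omega(d)\sim e^\sigma\cL$. The exceptional set of Lemma \ref{lem:boxes} is of smaller order. Let $\varepsilon,\epsilon\to0$.
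\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abstract}]
The Galois closure over $\Q$ of an unramified $G$-extension of $K$ gives an admissible pair $(\Gamma',\Gamma)$ such that $|\Gamma|\le|G|^2$ and $\Gamma$ surjects onto $G$. Conversely an unramified extension for any such pair contains a $G$-extension of $K$. One such pair is generated by the involutions of $G\wr C_2$ outside $G\times G$. Let $b(G)$ be the largest value of $e^\sigma$ over these finitely many pairs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Put mass $1-t$ uniformly on the pairs $(x_0,y)$, where $x_0$ generates the factor $C_2$, and mass $t$ uniformly on $\Omega$. For $N\ne G$ the set $C$ is not constant modulo $N$. So $h_N\ge a\,t\log(1/t)-O(t)$ for some $a>0$. This is positive for small $t$.
\end{proof}

We end this section with three examples.

\emph{A point mass.} For $(H_8\rtimes C_2,H_8)$ we have $r=3$. For $|N|=1,2,4$ the uniform measure gives $h_N=\log3$, $\log\frac32$, $\log\frac32$. The group is presented by three involutions, each commuting with the product of the other two, so $\mathcal B(G')=0$. Hence $A^-=3/2$ and $A^+=1/4$. Dividing by $|\mathrm{Aut}(G',G)|=48$ recovers both constants of Theorem \ref{thm:AK}.

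\emph{A rare group.} Let $G'=W/W_3$ on three colours, with centre $Z$, and let $G$ be its even part. Here $r=6$. The centralizer of $x\in C$ is $\langle x\rangle Z$, so always $h_Z\le\log\frac34$. For the uniform measure equality holds, and the other $h_N$ are larger. So only $X(\log X)^{-1/4+o(1)}$ fields have such an extension.

\emph{A smaller typical rate.} Let $A=\F_2[\langle b\rangle]^3$, where $b$ has order $2$. Let $G'=\langle a\rangle\times(A\rtimes\langle b\rangle)$ with $a$ of order $2$, and let $G=\langle A,ab\rangle\cong C_2^3\wr C_2$. Then $r=37$. There are three kinds of pairs in $\Omega$:
\begin{itemize}
\item those with $x\in bA$;
\item those with $x\in aA$ and $y\notin\langle a\rangle A$;
\item those with $x\in aA$ and $y\in\langle a\rangle A$.
\end{itemize}
Let their masses be $t_0,t_1,t_2$, and put $\gamma=t_1+2t_2$. Both $h$ and $h_A$ are largest when $\mu$ is uniform on each kind. In that case
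\[
h_A=H(t_0,t_1,t_2)-(t_1+t_2)\log2,\qquad h=h_A+\gamma\log8,
\]
and $h_N\ge h_{NA}+(t_2-t_0)\log[NA:N]$. So only the constraint $h_A\ge0$ matters when $t_2\ge t_0$.

For fixed $\gamma$, the function $h_A$ is largest at $(t_0:t_1:t_2)=(2:s:s^2)$ for some $s>0$. Along this curve $h$ increases up to $s=8$. But $h_A$ decreases for $s>1$, and vanishes at $s=5.06\ldots$, where $\gamma=1.7226\ldots$. Hence $e^\lambda=8^\gamma=35.95\ldots$, and $f(d)/r^{\omega(d)}\to0$ in probability.

\section{Future work and conjectures}

We have not treated even discriminants. We expect the same values of $\lambda$ and $\sigma$ for them. In the boundary case, some quotient of $G'$ has neither exponentially many nor exponentially few extensions, so their existence should be a random event, as it is for the $4$-rank. This suggests the following.

\begin{conjecture}
For every admissible pair of finite $2$-groups, $\log(1+f(d))/\omega(d)$ has a limiting distribution, supported on finitely many points.
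\end{conjecture}

By Theorem \ref{thm:typical} this holds, with a single point, outside the boundary case.

\end{document}
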